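\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}
\title{Ground states of the $\pm J$ random-bond Ising model lose\\
ferromagnetic order strictly before the Nishimori point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $\pm J$ Ising model with a concentration $p$ of antiferromagnetic bonds is
studied on the cubic lattice, and more generally on $\Z^d$ with $d\ge2$.
Gauge symmetry implies that the critical concentration $p_c$ of the ground states
is at most the concentration $p_N$ of the Nishimori point. Here the strict
inequality $p_c<p_N$ is proved. For a whole interval of concentrations the
spontaneous magnetization is positive at the Nishimori temperature, tends to zero
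as $T\to0$, and vanishes at $T=0$. Hence the ferromagnetic phase boundary does not
run vertically from the Nishimori point down to $T=0$. On these lattices this had
been seen only numerically. In two dimensions it also follows that minimum-weight
decoding of the toric code, with ties broken uniformly, has a strictly smaller
threshold than optimal decoding. The proof uses no computer.

\medskip\noindent
{\bf Keywords}: spin glasses, ground states, Nishimori line, reentrance.
\end{abstract}

\paragraph*{Introduction}

Consider $N=L^d$ Ising spins on a hypercubic lattice with periodic boundary
conditions, $d\ge 2$, with the energy
\begin{equation}
H=-\sum_{\langle u,v\rangle}J_{uv}\sigma_u\sigma_v .
\end{equation}
The bonds are independent, with $J_{uv}=-1$ with probability $p\le 1/2$ and
$J_{uv}=+1$ otherwise. Constrained disorder, where exactly $\lfloor pdN\rfloor$
bonds are negative, will be treated as well. The disorder average is written
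$[\,\cdot\,]_p$ and the thermal average $\langle\,\cdot\,\rangle_T$. At $T=0$ the
latter gives equal weight to all ground states. With $M=N^{-1}\sum_u\sigma_u$, the
critical concentration is
\begin{equation}
p_c=\sup\{p:\ \limsup_{L\to\infty}\,[\langle M^2\rangle_0]_p>0\}.
\end{equation}

A second threshold is defined on the Nishimori line \cite{nishimori81},
\[
1/T_N(p)=\beta(p)=\tfrac12\ln\frac{1-p}{p}.
\]
Let $\Lambda_R=[-R,R]^d\cap\Z^d$ and $S_R=\Lambda_R\setminus\Lambda_{R-1}$. Let
$m_R(p,T)$ be the value of $[\langle\sigma_0\rangle_T]_p$ in $\Lambda_R$ when the
spins on $S_R$ are fixed to $+1$. The spontaneous magnetization and the
concentration of the Nishimori point are
\begin{equation}
m(p,T)=\limsup_{R\to\infty}m_R(p,T),\qquad
p_N=\sup\{p:\ m(p,T_N(p))>0\}.
\end{equation}
Nishimori's gauge inequality gives $p_c\le p_N$.

Nishimori \cite{nishimori86} and Kitatani \cite{kitatani92} argued that the phase
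boundary below the Nishimori point is vertical, so that $p_c=p_N$. For $d=3$,
Hartmann \cite{hartmann99} obtained $p_c=0.222(5)$ from ground states with
$L\le14$. Later simulations gave $p_N=0.23180(4)$ \cite{hasenbusch07}, about two
error bars higher. Ceccarelli, Pelissetto and Vicari \cite{ceccarelli11} located
the boundary at $p=0.2295(2)$ for $T=1$ and at $p=0.2271(2)$ for $T=0.5$. This is
clear numerical evidence that it bends back, which is called {\em reentrance}. For
$d=2$ the estimates are $p_c\approx0.103$ and $p_N\approx0.109$
\cite{wang03,amoruso04}.

The existing proofs concern other models. For the Bethe lattice see
\cite{carlson90}. The closest work is by Pei \cite{pei26}, who shows that the
boundary is vertical in the Sherrington--Kirkpatrick model and gives
computer-assisted proofs of reentrance for mean-field multi-spin models and for a
decorated square lattice. As stated there, these results say nothing about
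$\Z^d$. Since both shapes occur, gauge symmetry alone cannot decide the question.

Here $p_c<p_N$ is proved on $\Z^d$ for every $d\ge2$. The bonds are read as noisy
measurements of a hidden spin configuration. A certain finite pattern of bonds,
called a {\em cage}, makes the ground states outside it independent of the bonds
in its center. Ground states therefore ignore a positive fraction of the
measurements. This loss is shown to be at least as harmful as a uniform increase
of $p$.

The next section develops these steps in three lemmas. The theorems are derived
afterwards, and the final section says what remains open.

\section*{Method}

Throughout, $I$ is a fixed compact subinterval of $(0,1/2)$. Positive constants
$c,C,C_1,\dots$ depend only on $d$ and $I$. For a set $K$ of sites, $E(K)$ is the
set of bonds with both ends in $K$. For a bond $e=uv$ we write
$\sigma_e=\sigma_u\sigma_v$. The bond is {\em broken} if $\sigma_e=-1$ and
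{\em unsatisfied} if $J_e\sigma_e=-1$. Finally, $\osc f=\max f-\min f$.

\paragraph*{Bonds as measurements.}
The following form of gauge symmetry is standard \cite{nishimori81,iba99}. Let the
$X_u=\pm1$ be uniform, independent, and independent of $J$, and put $Y_e=J_eX_e$.
Given $Y$, the law of $X$ is the Gibbs measure with bonds $Y$ at temperature
$T_N(p)$. Fix two sites $i,j$ and call $\tau=X_iX_j$ the {\em target}. Let
$F_T(Y)$ be the correlation $\langle\sigma_i\sigma_j\rangle_T$ computed with the
bonds $Y$. The substitution $\sigma_u\to X_u\sigma_u$ gives
\begin{equation}\label{gauge}
\langle\sigma_i\sigma_j\rangle_T=\tau F_T(Y),
\end{equation}
where the left side is computed with the bonds $J$. The {\em information} about
$\tau$ in an observation $O$ is $\Phi=\E\big(\E(\tau|O)^2\big)$. It cannot
decrease when more is observed. By the Cauchy--Schwarz inequality,
\begin{equation}\label{cs}
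|\E(\tau F)|\le\sqrt\Phi\qquad\text{for every function $F$ of $O$ with }|F|\le1 .
\end{equation}
This is the $\chi^2$-information, which Abbe and Boix-Adser\`a \cite{abbe20} used
in a bond-by-bond comparison with percolation; see also \cite{polyanskiy20}.

Since $\Phi=\E(\tau\,\E(\tau|O))$, the choice $O=Y$ gives
$\Phi=[\langle\sigma_i\sigma_j\rangle_{T_N(p)}]_p$. In the same way
\[
\varphi_R(p):=m_R(p,T_N(p))
\]
is the information about $X_0$ contained in $Y$ and $X|_{S_R}$. It is therefore
nonincreasing in $R$. It is also nonincreasing in $p$, because $p$ can be raised
by adding noise to $Y$. Its limit as $R\to\infty$ is thus positive for $p<p_N$ and
zero for $p>p_N$.

It is well known that $0<p_c\le p_N<1/2$. The first inequality is the Peierls
argument (cf.\ \cite{horiguchi82,dennis02}): at least half of the $k$ bonds of a
ground-state contour are negative, which has probability at most $(2\sqrt p)^k$.
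The last holds because $T_N(p)\to\infty$ as $p\to1/2$.

\paragraph*{The cage.}
Let $n$ be a large integer. The bonds of $E(\Lambda_{6n})$ form the {\em core},
and those of $E(\Lambda_{10n})\setminus E(\Lambda_{6n})$ form the {\em wall}. Put
$\Omega=\{z:7n\le\|z\|_\infty\le9n\}$. The cage is called {\em closed} if the wall
bonds have the following values:
\begin{itemize}
\item a bond joining $z\in\Omega$ to a site outside $\Omega$ equals
$(-1)^{z_1+\dots+z_d}$;
\item every other wall bond equals $+1$.
\end{itemize}
Thus $\Omega$ is a thick ferromagnetic shell, attached on both sides by a
checkerboard of {\em interface} bonds. No condition is placed on the core.

\begin{lemma}\label{cage}
There is $n=n(d)$ such that the following holds in every finite system containing
a closed cage.

(a) If no change of the spins in $\Lambda_{10n-1}$ lowers the energy of $\sigma$,
then $\sigma$ is constant on $S_{8n}$.

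(b) Let $f$ depend only on spins outside $\Lambda_{10n}$, with $|f|\le1$. Any
change of the core bonds changes $\langle f\rangle_T$ by at most $Ce^{-2/T}$. It
leaves $\langle f\rangle_0$ unchanged.
\end{lemma}

\begin{proof}
For (a) we show that the shell has few broken bonds, and then that one broken bond
on $S_{8n}$ would force many. The $O(\cdot)$ terms depend only on $d$.

{\em Step 1: the set $\Omega^\circ=\{z:7n<\|z\|_\infty<9n\}$ contains
$O(n^{d-3/2})$ broken bonds.}
Let $t=\lfloor\sqrt n\rfloor$. For $\rho\in\{7n,9n\}$, each axis $\alpha$ and each
sign, consider the piece of a face
\[
P_0=\{z:\ z_\alpha=\pm\rho,\ \ -(\rho-t-1)\le z_{\alpha'}<\rho-t-1
\text{ for all }\alpha'\ne\alpha\}.
\]
Let $P_1,\dots,P_t$ be its translates by $1,\dots,t$ steps along this axis, away
from $\Omega$. Their union is called a {\em plate}. The $4d$ plates are disjoint,
and so are the $4d$ sets $P_0$. All bonds inside a plate are ferromagnetic.

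For a given plate let $a_l$ be the number of broken bonds in $E(P_l)$,
$0\le l\le t$. Choose $k\in\{1,\dots,t\}$ with $a_k$ minimal. Setting the whole
plate to $+1$ does not lower the energy, and only $O(n^{d-1})$ bonds leave the
plate. Hence $a_1+\dots+a_t=O(n^{d-1})$ and $a_k=O(n^{d-1}/t)$.

Define $\sigma'$ from $\sigma$ by setting all spins of $\Omega$ to $+1$ and, in
every plate, copying the spins of $P_k$ to $P_1,\dots,P_{k-1}$. The number of
unsatisfied bonds changes as follows.
\begin{itemize}
\item In $E(\Omega)$ it decreases by $b(\Omega)$, the number of bonds broken there
by $\sigma$.
\item Inside a plate the bonds between $P_1,\dots,P_k$ become satisfied. So the
change is at most $\sum_{l=1}^{k}(a_k-a_l)\le a_k-a_1$.
\item Between $P_0$ and $P_1$ the change is at most $a_0+a_1+a_k$. To see this,
tile $P_0$ by pairs of neighbors. The two interface bonds of a pair have opposite
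signs. Exactly one of them is unsatisfied, unless the bond of the pair or its
translate in $P_1$ is broken. The number of unsatisfied interface bonds therefore
differs from $|P_0|/2$ by at most $a_0+a_1$ for $\sigma$, and by at most $a_k$ for
$\sigma'$.
\item The only other bonds affected are those leaving a plate sideways and the
interface bonds not covered by plates. There are $O(tn^{d-2})$ of them.
\end{itemize}
The total change is nonnegative and the terms $a_1$ cancel. Consequently
\[
b(\Omega^\circ)\le b(\Omega)-\sum_{\rm plates}a_0
\le2\sum_{\rm plates}a_k+O(tn^{d-2})=O(n^{d-3/2}).
\]

{\em Step 2: if $\sigma$ is not constant on $S_{8n}$, then
$b(\Omega^\circ)\ge c\,n^{d-1}$ with $c=c(d)$.}
This is a lattice version of the density estimate for minimal surfaces. Since
$S_{8n}$ is connected, it contains neighbors $u,v$ with $\sigma_u=-1$ and
$\sigma_v=+1$. Let $A_k$ be the set of minus sites in $u+\Lambda_k$ and
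$V_k=|A_k|$. For $k\le n-2$ all bonds touching $A_k$ are ferromagnetic. At most
$V_{k+1}-V_k$ of the bonds leaving $A_k$ end at a minus site. Flipping $A_k$ does
not lower the energy, so at most as many end at a plus site. By the isoperimetric
inequality on $\Z^d$, at least $2dV_k^{(d-1)/d}$ bonds leave $A_k$. Hence
\[
V_{k+1}\ge V_k+dV_k^{(d-1)/d}\ge\big(V_k^{1/d}+1/d\big)^d ,
\]
where the second step uses $V_k\ge1$ and $(1+1/d)^d-1<2\le d$. It follows that
$V_{n-2}\ge(n/d)^d$. The same argument applies to the plus sites around $v$. So
the cube $u+\Lambda_{n-1}\subset\Omega^\circ$ has at least $(n/d)^d$ sites of each
sign.

Join each minus site of this cube to each plus site by the path that adjusts the
coordinates in order. Every path contains a broken bond, and every bond lies on at
most $(2n)^{d+1}$ paths. Thus $b(\Omega^\circ)\ge(n/d)^{2d}(2n)^{-d-1}$. For large
$n$ this contradicts Step 1, which proves (a).

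For (b) let $T>0$ and condition on the spins outside $\Lambda_{10n-1}$. By (a), a
configuration that is not constant on $S_{8n}$ has energy at least $2$ above the
conditional minimum. These configurations have total probability at most
$2^{|\Lambda_{10n}|}e^{-2/T}$. If $\sigma$ is constant on $S_{8n}$, the sum of the
Boltzmann weight over the spins in $\Lambda_{8n-1}$ produces the same factor for
both values of the constant. Only this factor involves the core. So, given that
$\sigma$ is constant on $S_{8n}$, the mean of $f$ does not depend on the core.
This gives (b) with $C=4\cdot2^{|\Lambda_{10n}|}$. The case $T=0$ follows by
taking the limit.
\end{proof}

From now on $n$ is fixed. Put $\ell=62n$. A {\em block} is a rectangular box whose
side lengths lie between $\ell$ and $2\ell$. Up to translation there are finitely
many blocks. In each block we choose coordinates such that it contains
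$\Lambda_{31n}$, and the cage is placed at their origin.

\paragraph*{Seeing through the cage.}
At a fixed positive temperature a closed cage does not screen perfectly. The next
lemma shows that every nonconstant even function of the surface spins of a block
responds to the core, for a suitable choice of the bonds outside the cage.

Let $B$ be a block with surface $\partial B$. Let $\beta$ lie in a compact
interval $[\beta_-,\beta_+]\subset(0,\infty)$, which we fix so that its interior
contains $\beta(I)$. Let $Q>0$ and $h$ be functions of the spins on $\partial B$,
both invariant under the global flip. Assume that flipping one spin changes $Q$ by
a factor of at most $e^{4d\beta_+}$. For bond values $y\in\{\pm1\}^{E(B)}$ define
a probability measure on $\{\pm1\}^B$ by
\begin{equation}\label{mu}
\mu_y(\sigma)\propto Q(\sigma)\exp\Big(\beta\sum_{e\in E(B)}y_e\sigma_e\Big).
\end{equation}
Let $\mathcal Y$ be the set of all $y$ for which the cage is closed, and put
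\[
\Gamma=\max\{|\mu_y(h)-\mu_{y'}(h)|:\ y,y'\in\mathcal Y
\text{ differ only in the core}\}.
\]

\begin{lemma}\label{see}
One has $\osc h\le C\,\Gamma$, with $C$ independent of $Q$, $h$ and $\beta$.
\end{lemma}

\begin{proof}
Given any set of other spins, a spin takes each value with probability at least
$\kappa=(1+e^{8d\beta_+})^{-1}$. This remains true if bonds are deleted from
(\ref{mu}). For $K\subset B$ put
\[
h_{K,y}(s)=\mu_y(h\,|\,\sigma|_K=s),\qquad
\delta(K)=\max_{y\in\mathcal Y}\ \osc h_{K,y}.
\]
Then $\delta(B)=\osc h$. We bound $\delta(K_0)$ for $K_0=\Lambda_{6n}$ and then
enlarge $K$ one site at a time.

{\em Step 1: $\delta(K_0)\le C\Gamma$.}
Fix $y\in\mathcal Y$ and put $g=\mu_y(h)$ and $\theta=\tanh\beta$. Let $\mu^0$ be
$\mu_y$ with the core bonds deleted. For every choice $y'$ of the core bonds, the
definition of $\Gamma$ gives
\[
\Big|\mu^0\Big((h-g)\prod_{e\in E(K_0)}(1+\theta y'_e\sigma_e)\Big)\Big|
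\le2^{|E(K_0)|}\,\Gamma .
\]
For each core bond and each $s\in\{\pm1\}^{K_0}$,
\[
{\bf 1}\{\sigma_e=s_e\}=\sum_{y'_e=\pm1}\frac{1+s_ey'_e/\theta}{4}\,
(1+\theta y'_e\sigma_e).
\]
The absolute values of the two coefficients add up to $1/(2\theta)$. Multiplying
over the core, which is connected, we find
\[
\big|\mu^0\big((h-g){\bf 1}\{\sigma|_{K_0}=\pm s\}\big)\big|
\le\theta^{-|E(K_0)|}\Gamma .
\]
The event has probability at least $\kappa^{|K_0|}$. By flip symmetry the
conditional mean of $h$ on it is $h_{K_0,y}(s)$. Hence
$|h_{K_0,y}(s)-g|\le C\Gamma$ for all $s$.

{\em Step 2: two rules.}
We claim that $\delta(K\cup\{v\})\le C\delta(K)$ for $v\in B\setminus K$ in each
of the following cases.
\begin{enumerate}
\item[(R1)] $v$ has a neighbor $u\in K$ whose other $2d-1$ neighbors all lie in
$K$.
\item[(R2)] $v$ has two neighbors $u_1,u_2\in K$, and neither $u_1v$ nor $u_2v$ is
a wall bond.
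\end{enumerate}
As growth rules, (R1) is known as zero forcing \cite{burgarth07,aim08} and (R2) as
two-neighbor bootstrap percolation.

Fix $y\in\mathcal Y$ and $s\in\{\pm1\}^K$. Write
\begin{equation}\label{mix}
h_{K,y}(s)=\pi h^++(1-\pi)h^- ,
\end{equation}
where $h^\pm=h_{K\cup\{v\},y}(s,\pm1)$ and $\pi=\mu_y(\sigma_v=1\,|\,\sigma|_K=s)$.
All such probabilities lie in $[\kappa,1-\kappa]$. Therefore a change of
$\ln\frac{\pi}{1-\pi}$ by at least $4\beta$ changes $\pi$ by at least
$\gamma=2\beta_-\kappa$.

In case (R1) the site $u$ is not on $\partial B$, and all its neighbors lie in
$K\cup\{v\}$. So flipping $s_u$ leaves $h^\pm$ unchanged. It changes
$\ln\frac{\pi}{1-\pi}$ by exactly $\pm4\beta$, since $v$ is the only unconditioned
spin coupled to $u$. By (\ref{mix}), $\gamma|h^+-h^-|\le\delta(K)$.

In case (R2) let $y^\pm\in\mathcal Y$ be obtained from $y$ by giving the bonds
$u_1v,u_2v$ the values $\pm(s_{u_1},s_{u_2})$. This does not affect the numbers
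$h^+$ and $h^-$. The two values of $\ln\frac{\pi}{1-\pi}$ differ by $8\beta$. Let
$s'$ be $s$ with the spin $u_1$ flipped. Given $s'$, the two bonds exert zero
total field on $v$, for $y^+$ as well as for $y^-$. Hence
$h_{K,y^+}(s')=h_{K,y^-}(s')$, and
\[
\gamma|h^+-h^-|\le|h_{K,y^+}(s)-h_{K,y^-}(s)|\le2\delta(K).
\]

In both cases $h^+$ and $h^-$ lie within $2\delta(K)/\gamma$ of $h_{K,y}(s)$. Thus
$\delta(K\cup\{v\})\le(1+4/\gamma)\,\delta(K)$.

{\em Step 3: the rules lead from $K_0$ to $B$.}
Call the last coordinate the height. Two moves are used, in which sites already in
$K$ are skipped.

{\em Pyramid move.} If $K$ contains $[-w,w]^{d-1}$ at two consecutive heights,
then (R1) adds $[-w+1,w-1]^{d-1}$ at the next height, upwards or downwards. This
can be repeated, and it works inside the wall.

{\em Box move.} Let $K$ contain a box with at least three sites in each direction.
A full layer of $B$ can be added to any face, provided that the layer lies outside
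$\Lambda_{10n}$. Indeed, (R1) applied at an inner site of the face adds a first
site. The others follow one by one from (R2), using one neighbor in the box and
one in the new layer.

Starting from the top of $K_0$, pyramid moves reach height $10n+3$ with
$w=2n-3\ge1$. Now $K$ contains $[-1,1]^{d-1}\times[10n+1,10n+3]$, which lies
outside the cage. Box moves widen this set to
$[-31n,31n]^{d-1}\times[10n+1,10n+3]$. Downward pyramid moves then reach height
$-10n$ with $w=11n-1\ge10n$, so $K\supset\Lambda_{10n}$. Finally, box moves
enlarge $\Lambda_{10n}$ to $B$. At most $|B|$ sites have been added, so
$\delta(B)\le(1+4/\gamma)^{|B|}\delta(K_0)$.
\end{proof}

\paragraph*{Trading erasure for noise.}
Two settings will be needed.
\begin{enumerate}
\item[(A)] The system is any finite graph, possibly with multiple bonds, that
contains the cube $D=i+\Lambda_R$, $R\ge\ell$, as an induced subgraph. Every site
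of $D$ has $2d$ bonds, and $j\notin D$. Besides $Y$, all products $X_uX_j$ with
$u\notin D$ are observed.
\item[(B)] The system is the torus with $L\ge4\ell$, the region $D$ is the whole
torus, and only $Y$ is observed.
\end{enumerate}
Cut each axis of $D$ into intervals with lengths between $\ell$ and $2\ell$, such
that consecutive intervals share an endpoint. Their products are blocks which
overlap only in their surfaces and cover all bonds of $E(D)$. A block is
{\em regular} if it contains neither $i$ nor $j$. A cage is placed in each regular
block. Its bonds belong to no other block.

We compare two values of the information about $\tau=X_iX_j$.
\begin{itemize}
\item For $\Phi_{\rm er}$, all bonds have concentration $p$. In each cage that is
closed for the bond values $Y$, the core values of $Y$ are erased from the
observation.
\item For $\Phi_\varepsilon$, nothing is erased, but the concentration on $E(D)$
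is raised to $p+\varepsilon$.
\end{itemize}

\begin{lemma}\label{trade}
There is $\varepsilon=\varepsilon(d,I)>0$ such that
$\Phi_{\rm er}\le2\Phi_\varepsilon$ for all $p\in I$, in both settings.
\end{lemma}

\begin{proof}
We compare partial derivatives, following the scheme of Aizenman and Grimmett
\cite{aizenman91} for strict inequalities between critical points. Give each bond
$e\in E(D)$ its own concentration $p_e$. Mark each regular block $B$ independently
with probability $r_B$. The marks are observed, and a core is erased only if its
cage is closed and its block is marked. Let $O$ be the resulting observation,
$g(O)=\E(\tau|O)$ and $\Phi=\E g^2$. Derivatives are evaluated where all $p_e$
equal some $p'$ with $\beta=\beta(p')\in[\beta_-,\beta_+]$.

{\em Reduction to one block.}
Fix a regular block $B$. Write $O=(o,b)$, where $b$ consists of the mark of $B$
and the observed values of $Y$ on $E(B)$. The joint law of $X$ and $o$ does not
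depend on $r_B$ or on the $p_e$ with $e\in E(B)$. Given $X$ and $o$, the law of
$b$ depends only on $X|_B$. Denote it by $W(b\,|\,X|_B)$.

Erasures are decided by data that remain observed. Hence, given $o$, the law of
$X$ is an Ising measure without field in which the erased bonds and the bonds of
$E(B)$ are absent. In setting (A) the spins outside $D$ are in addition locked
together. The marginal of $X|_B$ is therefore a function $Q$ of the surface spins
as in Lemma~\ref{see}. Since $i,j\notin B$, the function $h=\E(\tau\,|\,o,X|_B)$
also depends only on the surface spins, and it is flip invariant. Moreover
$\E(\tau\,|\,o,\ Y|_{E(B)}=y)=\mu_y(h)$. Write $\Delta_B=\osc h$ and
$\Gamma_B=\Gamma$; both are functions of $o$.

{\em Derivative in $r_B$.}
The function $\Phi$ is affine in $r_B$. Let $g_0$ and $g_1$ be the conditional
means of $\tau$ when $B$ is unmarked and marked, respectively. As $g_1$ is a
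conditional mean of $g_0$, we have $-\partial\Phi/\partial r_B=\E(g_0-g_1)^2$.
Given $o$, take $y,y'$ attaining $\Gamma_B$. Each has conditional probability at
least $(p')^{|E(B)|}$. They give the same value of $g_1$, while their values of
$g_0$ differ by $\Gamma_B$. With Lemma~\ref{see} we obtain
\begin{equation}\label{dr}
-\frac{\partial\Phi}{\partial r_B}\ge\tfrac12(p')^{|E(B)|}\,\E\Gamma_B^2
\ge c\,\E\Delta_B^2 .
\end{equation}

{\em Derivative in $p_e$ for $e\in E(B)$.}
Given $o$, put $\bar h=\E(\tau|o)$ and
\[
P(b)=\sum_\sigma Q(\sigma)W(b|\sigma),\qquad
U(b)=\sum_\sigma Q(\sigma)\,(h(\sigma)-\bar h)\,W(b|\sigma),
\]
where $Q$ is normalized on $\{\pm1\}^B$. Then $\E(g^2|o)=\bar h^2+\sum_bU^2/P$,
with the sum over the possible $b$, and $|U/P|\le\Delta_B$. The probability vector
$W(\cdot|\sigma)$ is affine in $p_e\in[0,1]$, so
$\sum_b|\partial W/\partial p_e|\le2$. Thus $\sum_b|\partial P/\partial p_e|\le2$
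and $\sum_b|\partial U/\partial p_e|\le2\Delta_B$. Differentiating $U^2/P$ gives
\begin{equation}\label{dp}
\Big|\frac{\partial\Phi}{\partial p_e}\Big|\le6\,\E\Delta_B^2 .
\end{equation}

{\em The remaining bonds.}
The bonds of $E(D)$ that lie in no regular block belong to blocks containing $i$
or $j$, so their number is bounded. Such a bond $e$ plays no role in the erasures.
Let $O^e$ be $O$ with $Y_e$ reversed. Both $f(O)=\Pr(O)$ and $f(O)=g(O)\Pr(O)$
satisfy
\[
\frac{\partial f(O)}{\partial p_e}=\frac{f(O^e)-f(O)}{1-2p'} .
\]
Inserting this into $\Phi=\sum_O(g(O)\Pr(O))^2/\Pr(O)$, and then using
$\Pr(O^e)\le\frac{1-p'}{p'}\Pr(O)$, we find
\begin{equation}\label{dx}
-\frac{\partial\Phi}{\partial p_e}=\frac{\E\big(g(O)-g(O^e)\big)^2}{1-2p'}
\le\frac{2\Phi}{p'(1-2p')} .
\end{equation}

{\em Interpolation.}
Summing (\ref{dr})--(\ref{dx}) gives, uniformly in the system and in the $r_B$,
\begin{equation}\label{diff}
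-\sum_{e\in E(D)}\frac{\partial\Phi}{\partial p_e}
\le C_1\sum_B\Big(-\frac{\partial\Phi}{\partial r_B}\Big)+C_2\Phi .
\end{equation}
Choose $\varepsilon>0$ such that $\varepsilon C_1\le1$, $\varepsilon C_2\le\ln2$
and $\beta(p+\varepsilon)\ge\beta_-$ for all $p\in I$. Along the path
$p_e=p+(1-\lambda)\varepsilon$, $r_B=\lambda$, $0\le\lambda\le1$, inequality
(\ref{diff}) yields $d\Phi/d\lambda\le\varepsilon C_2\Phi$. The path starts at
$\Phi_\varepsilon$ and ends at $\Phi_{\rm er}$. Hence
$\Phi_{\rm er}\le e^{\varepsilon C_2}\Phi_\varepsilon\le2\Phi_\varepsilon$.
\end{proof}

\section*{Results}

Without any erasure, (\ref{gauge}) and (\ref{cs}) give Nishimori's bound
\begin{equation}\label{old}
\big|[\langle\sigma_i\sigma_j\rangle_T]_p\big|\le\sqrt{\varphi_R(p)}
\qquad(j\notin i+\Lambda_R).
\end{equation}
At low temperature the concentration on the right can now be shifted by an amount
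that does not depend on $R$ or on the size of the system.

\begin{theorem}\label{corr}
For $d\ge2$ and a compact interval $I\subset(0,1/2)$ there are
$\varepsilon,C>0$ such that, for every system as in (A), all $p\in I$ and all
$T\ge0$,
\begin{equation}\label{new}
\big|[\langle\sigma_i\sigma_j\rangle_T]_p\big|
\le\sqrt{2\varphi_R(p+\varepsilon)}+CR^de^{-2/T}.
\end{equation}
The last term is zero for $T=0$.
\end{theorem}

\begin{proof}
Let $\tilde Y$ be $Y$ with all erased values replaced by $+1$. It is a function of
the observation. There are at most $CR^d$ cages, and none contains $i$ or $j$.
Applying Lemma~\ref{cage}(b) to one cage after another gives
$|F_T(Y)-F_T(\tilde Y)|\le CR^de^{-2/T}$. By (\ref{cs}) and Lemma~\ref{trade},
\[
|\E(\tau F_T(\tilde Y))|\le\sqrt{\Phi_{\rm er}}\le\sqrt{2\Phi_\varepsilon}.
\]
Revealing in addition $X_uX_j$ for all $u\in i+S_R$ shows that
$\Phi_\varepsilon\le\varphi_R(p+\varepsilon)$. Now use (\ref{gauge}).
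\end{proof}

The main result follows. It holds for both orders of the limits $L\to\infty$ and
$T\to0$.

\begin{theorem}\label{main}
For every $d\ge2$ there is $\varepsilon>0$ such that for all
$p\in(p_N-\varepsilon,1/2]$:

(a) $[\langle M^2\rangle_0]_p\to0$ as $L\to\infty$, and $m(p,0)=0$;

(b) $\lim_{T\to0}\limsup_{L\to\infty}[\langle M^2\rangle_T]_p=0$ and
$\lim_{T\to0}m(p,T)=0$;

(c) $[\langle M^2\rangle_0]_p\to0$ also for constrained disorder.

\noindent In particular $p_c\le p_N-\varepsilon$.
\end{theorem}

\begin{proof}
Take $I=[p_N/2,p_N]$. Decrease the $\varepsilon$ of Theorem~\ref{corr}, if
necessary, so that $\varepsilon\le p_N/2$. Let $p_N-\varepsilon<p\le p_N$. Then
$\varphi_R(p+\varepsilon)\to0$ as $R\to\infty$. (For $p>p_N$ the argument below
applies without cages and with (\ref{old}) in place of (\ref{new}).)

For fixed $R$, the bound (\ref{new}) applies to all but a fraction $O(R^d/N)$ of
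the pairs $i,j$ of the torus. So its right side bounds
$\limsup_L[\langle M^2\rangle_T]_p$. It also bounds $|m_{R'}(p,T)|$ for all
$R'>R$, as one sees by merging the sites of $S_{R'}$ into a single site $j$.
Setting $T=0$ and letting $R\to\infty$ gives (a). Letting first $T\to0$ and then
$R\to\infty$ gives (b).

For (c) we begin with independent bonds. Fix $R$ and $j$. Take $k\ge cN/R^d$
disjoint and mutually nonadjacent cubes $i_a+\Lambda_R$, $a=1,\dots,k$, that do
not contain $j$. Erase the cores of the closed cages in all of them, and reveal
$X_uX_j$ for all $u$ outside the cubes. Given this observation, the targets
$\tau_a=X_{i_a}X_j$ are independent. Their conditional means $g_a$ are independent
random variables, because $g_a$ is determined by the $X_uX_j$ in cube $a$ and the
$J_e$ touching it. As in the proof of Theorem~\ref{corr},
$\E|g_a|\le\sqrt{2\varphi_R(p+\varepsilon)}$.

By (\ref{gauge}) and Lemma~\ref{cage}(b),
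$\langle\sigma_{i_a}\sigma_j\rangle_0=\tau_af_a$, where $f_a$ is a function of the
observation and $|f_a|\le1$. Therefore
\[
\frac1k\sum_a\langle\sigma_{i_a}\sigma_j\rangle_0
\le\sqrt{2\varphi_R(p+\varepsilon)}+\zeta,\qquad
\zeta=\frac1k\sum_a\Big((\tau_a-g_a)f_a+|g_a|-\E|g_a|\Big).
\]
The two independence properties give $\E\zeta^2\le4/k$. Constrained disorder is
obtained by conditioning on the number of negative bonds, an event of probability
at least $cN^{-1/2}$. The conditional mean of $\zeta^2$ is thus at most
$C\sqrt N/k$, which tends to zero. Now average over all translates of a fixed
array of cubes, omitting each time the cube that contains $j$, if there is one.
This gives $\limsup_L[\langle M^2\rangle_0]_p\le\sqrt{2\varphi_R(p+\varepsilon)}$
for constrained disorder. Let $R\to\infty$.
\end{proof}

Part (c) covers the ensemble used in \cite{hartmann99}. For $d=3$ the estimates
quoted above give $p_N-p_c=0.010(5)$, and Theorem~\ref{main} shows that the true
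difference is positive.

In simulations the Nishimori point is usually located with periodic boundary
conditions or with domain walls. The strict inequality holds for these definitions
too. To treat domain walls, choose for each axis $\alpha$ a {\em seam}, that is,
the bonds crossing one hyperplane perpendicular to this axis. Multiply them by a
variable $w_\alpha=\pm1$ which is summed over together with the spins. The system
then selects periodic or antiperiodic boundary conditions by itself. It is ordered
in the domain-wall sense if $[\langle w_1\rangle_T]_p\to1$.

\begin{theorem}\label{torus}
For $d\ge2$ and a compact interval $I\subset(0,1/2)$ there is $\varepsilon>0$ such
that for all $p\in I$, all $L\ge4\ell$ and all sites $i,j$ of the torus,
\begin{align}
[\langle\sigma_i\sigma_j\rangle_0]_p^2
&\le2\,[\langle\sigma_i\sigma_j\rangle_{T_N(p+\varepsilon)}]_{p+\varepsilon},
\label{two}\\
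[\langle w_1\rangle_0]_p^2
&\le[\langle w_1\rangle_{T_N(p+\varepsilon)}]_{p+\varepsilon}.\label{twist}
\end{align}
Here (\ref{two}) refers to the periodic system and (\ref{twist}) to the system
with seams.
\end{theorem}

\begin{proof}
In setting (B), Lemma~\ref{cage}(b) shows that $F_0(Y)$ is a function of the
erased observation. So (\ref{two}) follows from (\ref{gauge}), (\ref{cs}) and
Lemma~\ref{trade}.

For (\ref{twist}), add uniform hidden signs $w^*_\alpha$ to $X$, multiply $Y$ by
$w^*_\alpha$ on seam $\alpha$, and take the target $\tau=w_1^*$. Then
(\ref{gauge}) holds with $w_1$ in place of $\sigma_i\sigma_j$, and
$\Phi_\varepsilon$ is the right side of (\ref{twist}). A seam can be moved by
multiplying the spins in a slab by $w_\alpha$, and the hidden spins by
$w^*_\alpha$. This changes neither $Y$ nor the target. When a given block is
considered, we may therefore assume that no seam touches it. The proofs of
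Lemma~\ref{cage}(b) and of (\ref{dr}) and (\ref{dp}) then apply, with $w$ and
$w^*$ counted among the variables outside the block. All blocks can now be taken
as regular. Hence (\ref{diff}) holds with $C_2=0$, and
$\Phi_{\rm er}\le\Phi_\varepsilon$.
\end{proof}

Averaging (\ref{two}) over $i$ and $j$ gives the same inequality for $M^2$. In
either sense, then, order of the ground states at $p$ implies order on the
Nishimori line at $p+\varepsilon$.

For $d=2$ the system with seams describes the toric code under independent bit
flips \cite{dennis02,wang03}. The negative bonds are the errors and the frustrated
plaquettes are the syndrome. The unsatisfied bonds of a ground state form a
correction of minimum weight, which succeeds exactly if $w_1=w_2=1$. Optimal
decoding succeeds with probability tending to one exactly if
$[\langle w_1\rangle_{T_N(p)}]_p\to1$. Both thresholds lie in $(0,1/2)$
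\cite{dennis02}. By (\ref{twist}), the decoder that picks a minimum-weight
correction uniformly at random has a threshold strictly below the optimal one.

\section*{Conclusion}

For the nearest-neighbor $\pm J$ Ising model in three dimensions, and in every
other dimension $d\ge2$, it was proved that
\begin{equation}
p_c<p_N .
\end{equation}
For $p$ slightly below $p_N$ the spontaneous magnetization satisfies
\begin{equation}
m(p,T_N(p))>0,\qquad \lim_{T\to0}m(p,T)=m(p,0)=0 .
\end{equation}
Cooling to zero temperature thus removes the ferromagnetic order, and the
prediction $p_c=p_N$ is false on these lattices.

The gap $\varepsilon$ can in principle be computed from the proof, but it is
extremely small. It does not narrow the numerical error bars on $p_c$, and the
method gives no critical exponents. The argument uses equal weights for degenerate
ground states; a selection rule that inspects the cores of the cages is not
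covered. Finally, at a fixed small $T>0$ the magnetization is shown to be small,
not to be zero. Whether it vanishes on a whole interval of positive temperatures
for some $p<p_N$, as the simulations \cite{ceccarelli11} indicate, remains open.

\end{document}
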